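\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Eb}{\mathbb E}\newcommand{\Mb}{\mathbb M}\newcommand{\Rb}{\mathbb R}\newcommand{\Zb}{\mathbb Z}
\newcommand{\Ac}{\mathcal A}\newcommand{\Bc}{\mathcal B}\newcommand{\Dc}{\mathcal D}\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}\newcommand{\Ic}{\mathcal I}\newcommand{\Jc}{\mathcal J}\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}\newcommand{\Me}{\mathcal M}\newcommand{\Nc}{\mathcal N}\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}\newcommand{\Xc}{\mathcal X}
\newcommand{\mf}{\mathfrak m}\newcommand{\wf}{\mathfrak w}
\newcommand{\tc}{\mathsf c}\newcommand{\tr}{\mathsf r}\newcommand{\ta}{\mathsf a}\newcommand{\td}{\mathsf d}
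\newcommand{\dirac}{\boldsymbol\delta}\newcommand{\nin}{n_{\mathrm{in}}}\newcommand{\cin}{c_{\mathrm{in}}}

\begin{document}
\title{Fluctuations and large deviation cumulants in wave kinetic theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger equation with Gaussian initial data, without noise or forcing, on a generic flat torus of size $L$ in dimension $d\geq3$. For the scaling laws $\alpha=L^{-\gamma}$ with $1<\gamma<\min(2,d/2)$, we compute the asymptotics of all joint cumulants of the empirical spectrum, at their natural size $L^d$, over the whole lifespan of the wave kinetic equation. The limits are generated by the large deviation Hamiltonian predicted by Guioth, Bouchet and Eyink. In particular, the fluctuations are asymptotically Gaussian and solve the fluctuating wave kinetic equation, whose noise is produced by the deterministic dynamics. We also show that the corresponding path large deviation principle does not hold globally: some paths of infinite action have finite cost.
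\end{abstract}
\maketitle

\section{Introduction}

Propagation of chaos says that any fixed number of Fourier modes become independent in the kinetic limit. For the nonlinear Schr\"odinger (NLS) equation this was proved by Deng and Hani \cite{DH2}. It does not describe the statistics of the quantity one measures, namely the spectrum summed over a region of wave numbers. Such a sum involves about $L^d$ modes. A correlation of size $L^{-d}$ between two of them changes its variance at leading order, and a correlation of size $L^{-d(r-1)}$ among $r$ of them changes its $r$-th cumulant.

In this paper we compute the effect of all these correlations. The result describes the fluctuations around the wave kinetic equation, and identifies the large deviation functional to every order.

\subsection{The kinetic setup}
Let $d\geq3$, $N=L^d$ and $\Zb_L^d=(L^{-1}\Zb)^d$. After a linear change of variables, a flat torus of size $L$ becomes $\Rb^d/L\Zb^d$ with dispersion relation $\omega(k)=k\cdot\beta k$, where $\beta$ is a positive definite symmetric matrix. We also write $\omega$ for the Fourier multiplier. Consider
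\begin{equation}\label{nls}\tag{NLS}
i\partial_su=\omega u+\alpha|u|^2u,\qquad u=N^{-1/2}\sum_{k\in\Zb_L^d}\widehat u(s,k)e^{2\pi ik\cdot x},\qquad \widehat u(0,k)=\sqrt{\nin(k)}\,\eta_k,
\end{equation}
where $\nin\geq0$ is Schwartz and the $\eta_k$ are independent standard complex Gaussians. We take $\alpha=L^{-\gamma}$, and define the kinetic time $T=\alpha^{-2}$.

Write $f_j=f(k_j)$ and $\Delta f=f_1-f_2+f_3-f_4$. With $k_4=k$, the wave kinetic equation is
\begin{equation}\label{wke}\tag{WKE}
\partial_tn=\Kc(n):=4\pi\int(n_1n_2n_3-nn_2n_3+n_1nn_3-n_1n_2n)\,\dirac(\Delta k)\dirac(\Delta\omega)\,dk_1dk_2dk_3.
\end{equation}
Throughout, $\tau>0$ is any time such that \eqref{wke} has a nonnegative solution $n\in C([0,\tau];\mathcal S(\Rb^d))$ with $n(0)=\nin$. For $t\in[0,\tau]$ and real $\varphi\in C_b^\infty(\Rb^d)$, define
\[F(t,\varphi)=\sum_{k\in\Zb_L^d}\varphi(k)|\widehat u(Tt,k)|^2.\]
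We set $F=0$ if \eqref{nls} has no smooth solution on $[0,\tau T]$.

\subsection{Cumulants of all orders}
Let $d\mu=\dirac(\Delta k)\dirac(\Delta\omega)\,dk_1\cdots dk_4$. The four-wave form of the Hamiltonian of \cite{GBE} is the polynomial
\[\Hc(n,p)=\pi\int n_1n_2n_3n_4\,\Delta p\,\big(\Delta p+\Delta(1/n)\big)\,d\mu.\]
Fix times $t_1,\dots,t_r\in[0,\tau]$ and test functions $\varphi_1,\dots,\varphi_r$. For $\lambda\in\mathbb C^r$ consider the boundary value problem
\begin{equation}\label{ham}
\begin{gathered}
\partial_tn^\lambda=\frac{\delta\Hc}{\delta p}(n^\lambda,p^\lambda),\qquad \partial_tp^\lambda=-\frac{\delta\Hc}{\delta n}(n^\lambda,p^\lambda),\\
p^\lambda(\tau+)=0,\qquad p^\lambda(t_j-)-p^\lambda(t_j+)=\lambda_j\varphi_j,\qquad n^\lambda(0)=\frac{\nin}{1-\nin p^\lambda(0-)},
\end{gathered}
\end{equation}
where jumps at equal times are added. For small $\lambda$ it has a unique solution near $(n,0)$, holomorphic in $\lambda$ (Lemma \ref{limit}). Define
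\[\Ic(\lambda)=-\int\log\big(1-\nin p^\lambda(0-)\big)\,dk+\int_0^\tau\Big(\Hc-\int n^\lambda\frac{\delta\Hc}{\delta n}\,dk\Big)(n^\lambda,p^\lambda)\,dt.\]
This is the value that the theory of \cite{GBE} predicts for $\lim N^{-1}\log\Eb\exp\sum_j\lambda_jF(t_j,\varphi_j)$. Let $\kappa_r$ denote the joint cumulant.

\begin{thm}[Limit of all cumulants]\label{main}
Fix $d\geq3$ and $1<\gamma<\min(2,d/2)$. For Lebesgue almost every $\beta$, the following holds for all $\nin$ and $\tau$ as above. For every $A>0$, the equation \eqref{nls} has a smooth solution on $[0,\tau T]$ with probability $1-O(L^{-A})$. Moreover, for every $r\geq1$ and all $(t_j,\varphi_j)$,
\begin{equation}\label{cumlimit}
\lim_{L\to\infty}L^{-d}\,\kappa_r\big(F(t_1,\varphi_1),\dots,F(t_r,\varphi_r)\big)=\partial_{\lambda_1}\cdots\partial_{\lambda_r}\Ic(0).
\end{equation}
\end{thm}

The case $r=1$ is the kinetic equation itself. The point of the theorem is the case $r\geq2$.

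\subsection{Gaussian fluctuations}
Let $\varphi^{(j)}(t)$ solve the backward equation $-\partial_t\varphi^{(j)}=D\Kc(n)^*\varphi^{(j)}$ for $t\leq t_j$, with $\varphi^{(j)}(t_j)=\varphi_j$.

\begin{cor}[Fluctuating wave kinetic equation]\label{clt}
In the setting of Theorem \ref{main}, the variables $L^{-d/2}(F(t_j,\varphi_j)-\Eb F(t_j,\varphi_j))$ converge jointly, in law and in all moments, to a centered Gaussian vector with covariance
\[\int\nin^2\,\varphi^{(i)}(0)\varphi^{(j)}(0)\,dk+2\pi\int_0^{\min(t_i,t_j)}\!\!\int n_1n_2n_3n_4\,\Delta\varphi^{(i)}\Delta\varphi^{(j)}\,d\mu\,dt.\]
\end{cor}

Equivalently, the limit field solves $dX=D\Kc(n)X\,dt+dW$. Here $X(0)$ is a white noise of intensity $\nin^2$, and $W$ is an independent Gaussian martingale with $d\langle W(\varphi)\rangle=2\pi\int n_1n_2n_3n_4(\Delta\varphi)^2d\mu\,dt$. The noise $W$ has no counterpart in \eqref{nls}, where only the initial data are random.

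\subsection{Large deviations}
One may ask whether Theorem \ref{main} can be upgraded to a large deviation principle at speed $L^d$, with the action $\sup_p\int(\langle p,\partial_tn\rangle-\Hc)\,dt$ proposed in \cite{GBE}. Since $\Hc$ is unchanged when a multiple of $\omega$ is added to $p$, this action is infinite unless $\int\omega n\,dk$ is constant in time. However, such paths can have finite cost.

\begin{thm}[Jumps have finite cost]\label{jump}
Let $0<\gamma<d$, let $\beta$ be arbitrary and let $\nin\not\equiv0$. There are $s_0,c_0,C_0>0$ such that for large $L$, with probability at least $e^{-C_0L^d}$, the equation \eqref{nls} has a smooth solution on $[0,s_0]$ and
\[L^{-d}\sum_k\omega(k)\big(|\widehat u(s_0,k)|^2-|\widehat u(0,k)|^2\big)\geq c_0.\]
\end{thm}

So the predicted principle fails in any topology in which the quadratic energy is continuous, although its prediction for every cumulant is correct.

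\subsection{Background literature}
Deng and Hani derived \eqref{wke} for short kinetic times and $0<\gamma\leq1$ in \cite{DH1,DH3}, and over its full lifespan in \cite{DH4}. Propagation of chaos is proved in \cite{DH2} with errors $O(L^{-\nu})$ for a small $\nu$, which is too large to detect the correlations studied here. Fluctuations and large deviations are listed as a main open direction in \cite{DH4}, where it is suggested that the cumulant estimates of that paper should be sufficient for $\gamma\leq1$. Collot and Germain \cite{CG} showed that generic non-rectangular tori behave better than rectangular ones, and reached the kinetic time on them up to a small polynomial loss. The Hamiltonian $\Hc$ was derived formally in \cite{GBE}, where it is written for three-wave interactions; see also \cite{DB}.

For hard spheres, fluctuations and large deviations were obtained for short times in \cite{BGSS}, and the central limit theorem was recently extended to the regular lifespan of the Boltzmann equation in \cite{OAI}. A different failure of a predicted rate function, also tied to the energy, occurs in Kac's model \cite{Hey}. We know of no earlier result of the type \eqref{cumlimit}, with $r\geq2$, for a Hamiltonian wave equation at the kinetic timescale.

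Theorem \ref{main} does not cover $\gamma\leq1$. The condition $\gamma>1$ is used to make interactions with small momentum transfer harmless, see Lemma \ref{count}. In dimension $3$ or $4$ we cover all exponents between $1$ and the threshold $d/2$, at which trivial resonances take over.

\subsection{Idea of the proof}
After adding a source $\sum\lambda_jF(t_j,\varphi_j)$, all cumulants become derivatives of a single two-point function. We use the response fields of Martin, Siggia and Rose \cite{MSR} and the skeleton expansion of Luttinger and Ward \cite{LW,LL} to write a closed formal equation for this function. One diagram in the equation has size one, and it produces $\Hc$. The others are small, by a counting algorithm modelled on the molecule algorithm of \cite{DH1}. The only obstruction consists of ladders that carry no momentum. These are powers of the linearization of the leading diagram, which has small spectral radius by causality. We can thus solve the truncated equation on all of $[0,\tau]$, holomorphically in a coupling constant $z$ near $[0,1]$.

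The Duhamel series of $u$ is a series in $z$ that need not converge at $z=1$. We re-expand it in a conformal variable, a resummation device familiar in physics (see \cite{BFPW}). To bound the new coefficients pathwise, we run several \emph{replicas} of the equation, with different complex couplings, and apply Cauchy's estimates to their joint moments. The kinetic limit of the replicas exists as long as $n$ does, by the Cauchy--Schwarz inequality. The same argument bounds the linearized flow, which gives stability. None of the estimates of \cite{DH1,DH2,DH3,DH4} is used.

\subsection{Organization of the paper}
Section \ref{prelim} states the main estimate, Proposition \ref{key}. Section \ref{conclude} deduces Theorem \ref{main} and Corollary \ref{clt} from it. The proposition is proved in Sections \ref{arith}--\ref{proofkey}, and Theorem \ref{jump} in Section \ref{lastsec}.

\section{Preliminary reductions}\label{prelim}
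\subsection{Parameters and notations}
The exponent $\theta=\theta(d,\gamma)>0$ is fixed in Lemma \ref{count}. Let $\varepsilon_1$ be small depending on $(d,\theta)$, and set
\[K=\lfloor(\log L)^2\rfloor,\qquad B=L^{\varepsilon_1^2},\qquad \mf=NT^{-1/2},\qquad \ell=L^{1/(2d)},\qquad D=2d+2.\]
The frequency cutoff $\Lambda$ is either $L^{\varepsilon_1}$ or $L^{2\varepsilon_1^2}$, and Sections \ref{arith}--\ref{proofkey} apply to both choices. Constants in $\lesssim$ may depend on all fixed data, but not on $L$. We write $X\prec Y$ if $X\lesssim\Lambda^CY$ with $C$ depending only on $d$. Let $0\leq\chi\leq1$ be smooth and radial, equal to $1$ for $|k|\leq1$ and supported in $|k|\leq2$. Sharp frequency projections are denoted by $\Pi$.

\subsection{Reduction of (\ref{nls})}
The mass is conserved. After multiplying $u$ by a time-dependent phase, we may therefore replace $|u|^2u$ by
\[\Nc(u)=(|u|^2-2N^{-1}\|u\|_{L^2}^2)u.\]
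The equation remains Hamiltonian. We insert a coupling constant $z$ in front of $\Nc$. As in \cite{DH1}, the variables $a_k(t)=e^{iTt\omega(k)}\widehat u(Tt,k)$ then solve
\begin{equation}\label{ak}
\partial_ta_{k_4}=-\frac{iz}{\mf}\sum_{\Delta k=0}\epsilon\,e^{-iTt\Delta\omega}a_{k_1}\overline{a_{k_2}}a_{k_3}.
\end{equation}
Here $\epsilon=1$ if $k_2\notin\{k_1,k_3\}$, $\epsilon=-1$ if $k_1=k_2=k_3$, and $\epsilon=0$ otherwise.

\subsection{The conformal expansion}
Let $\Oc\subset\mathbb C$ be the set of points within a small distance of $[0,1]$. Let $\psi$ be the conformal map from the unit disc onto $\Oc$ with $\psi(0)=0$ and $\psi'(0)>0$. Its Taylor coefficients are real and bounded, and $\psi(w_*)=1$ for some $w_*\in(0,1)$.

Treating $w$ as a real variable, let $u(w)=\sum_ju_jw^j$ be the formal power series solution of
\begin{equation}\label{formal}
i\partial_su=\omega u+\psi(w)\alpha\Nc(u),\qquad\widehat u(0,k)=\chi(k/B)\sqrt{\nin(k)}\,\eta_k.
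\end{equation}
Let $Y(s;w)=\sum_jY_j(s)w^j$ be the formal solution operator, from time $0$ to time $s$, of the linearization of \eqref{formal}. By induction, $u_j$ has frequencies at most $2(2j+1)B$, and $Y_j$ changes $|k|$ by at most $4jB$. Let $F_i(w)$ be the formal series obtained by inserting $u(w)$ in $F(t_i,\varphi_i)$.

\begin{prop}\label{key}
Fix $q,r\geq1$ and $(t_i,\varphi_i)_{i\leq r}$. If $\Oc$ is thin enough, then the following hold uniformly for $j\leq K$, $s\in[0,\tau T]$ and $x$, with $C$ depending only on $d$.
\begin{enumerate}
\item $\Eb|u_j(s,x)|^{2q}\lesssim(T^{1/4}L^{C\varepsilon_1^2})^{2q}$.
\item $\Eb\|Y_j(s)\Pi_{\leq\Lambda/2}\|_{L^2\to L^2}^2\lesssim L^C$, where $\Lambda=L^{\varepsilon_1}$.
\item There are holomorphic functions $f_L$ on the unit disc, bounded uniformly in $L$, such that $f_L(w_*)\to\partial_{\lambda_1}\cdots\partial_{\lambda_r}\Ic(0)$. The coefficients of $w^j$ in $f_L$ and in $N^{-1}\kappa_r(F_1(w),\dots,F_r(w))$ differ by $O(L^{-1})$.
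\end{enumerate}
\end{prop}

\section{Proof of Theorem \ref{main}}\label{conclude}
In this section we assume Proposition \ref{key} and take $\Lambda=L^{\varepsilon_1}$. Fix $r$, then a large $A$, then $q$ large depending on $(r,A,\varepsilon_1)$, and finally $\Oc$. Exponents $C'$ may depend on $A$. A quantity is \emph{negligible} if it is $O(L^{-m})$ for every $m$. For instance, $L^{C'}w_*^K$ is negligible.

\subsection{The approximate solution}
Let $U=\sum_{j\leq K}w_*^ju_j$. By Bernstein's inequality and \eqref{formal}, the first derivatives of $u_j$ in $(s,x)$ satisfy the bound in Proposition \ref{key}(1), with $q$ replaced by $q/3$ and a larger $C$. We apply Sobolev embedding and Markov's inequality, and then differentiate \eqref{formal} repeatedly. Outside an event of probability $O(L^{-A})$, this gives
\begin{equation}\label{linf}
\|\partial_s^mu_j\|_{L^\infty_{s,x}}\lesssim_mT^{1/4}L^{C\varepsilon_1^2(m+1)}\qquad(j\leq K,\ m\geq0).
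\end{equation}
Here we used $\alpha T^{1/2}=1$. Markov's inequality also bounds $\int\|Y_j\Pi_{\leq\Lambda/2}\|\,ds$, and the equation for $Y_j$ then gives
\begin{equation}\label{ysup}
\sup_s\|Y_j(s)\Pi_{\leq\Lambda/2}\|\leq L^{C'}\qquad(j\leq K).
\end{equation}
We may also assume that $u(0)-U(0)$ is negligible in $H^d$, since $\nin$ is Schwartz. Let $E$ be the event on which all this holds. On $E$, the function $U$ solves $i\partial_sU=\omega U+\alpha\Nc(U)$ up to an error that is negligible in $H^d$, because only terms of degree $>K$ in $w_*$ fail to cancel.

\subsection{The linearized flow}
Let $\Jc(s,s')$ be the propagator of $i\partial_sv=\omega v+\alpha D\Nc(U)v$.

\begin{lem}\label{stab}
On $E$ we have $\|\Jc(s,s')\|_{H^d\to H^d}\leq L^{C'}$ for $s,s'\in[0,\tau T]$.
\end{lem}
\begin{proof}
It suffices to bound $J_*=\sup_{s,s'}\|\Jc(s,s')\|_{L^2\to L^2}$, which is finite. Indeed, a derivative of $v$ solves the same equation with a source controlled by lower derivatives.

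\emph{Low frequencies.} The series $Y(s;w)$ is symplectic, so its inverse is its symplectic adjoint. By \eqref{ysup} and the frequency localization of $Y_j$, the coefficients of order $j\leq K$ of $Y(s;w)Y(s';w)^{-1}\Pi_{\leq\Lambda/4}$ are bounded by $L^{C'}$. Their sum at $w=w_*$ solves the linearized equation up to a negligible error, and changes $|k|$ by at most $4KB$. Duhamel's formula gives, with $\delta_L$ negligible,
\[\|\Jc\Pi_{\leq\Lambda/4}\|\leq L^{C'}+\delta_LJ_*,\qquad\|\Pi_{>\Lambda/4}\Jc\Pi_{\leq\Lambda/8}\|\leq\delta_LJ_*.\]
Since $\Jc$ is also symplectic, duality gives $\|\Pi_{\leq\Lambda/8}\Jc\Pi_{>\Lambda/4}\|\leq\delta_LJ_*$. Suppose that the equation projected onto $|k|>\Lambda/8$ has a bounded propagator. Then $\|\Jc\Pi_{>\Lambda/4}\|\lesssim1+L^{C'}\delta_LJ_*$, and $J_*\lesssim L^{C'}$ follows.

\emph{High frequencies.} We bound the projected propagator by a superadiabatic argument, in the spirit of \cite{Nen}. We may work on a finite set of frequencies $|k|>\Lambda/8$, as the bounds will not depend on this set. The projected equation is
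\[i\dot v=(\omega+V)v+W\overline v.\]
Here $V$ and $W$ are the compressions of multiplication by $2\alpha(|U|^2-N^{-1}\|U\|_{L^2}^2)$ and by $\alpha U^2$. We have $\omega\gtrsim\Lambda^2$, and $\|\partial_s^mV\|+\|\partial_s^mW\|\lesssim_m\Lambda^{m+1}$ by \eqref{linf}. Set $\Xi_0=0$ and
\[\Xi_{j+1}=\int_0^\infty e^{-\sigma\omega}\big(i\dot\Xi_j-V\Xi_j-\Xi_jV-\Xi_jW^*\Xi_j-W\big)e^{-\sigma\omega}\,d\sigma.\]
By induction $\|\partial_s^m(\Xi_{j+1}-\Xi_j)\|\lesssim_{m,j}\Lambda^{m-j-1}$. For a large fixed $j$, the operator $\Xi=\Xi_j$ therefore has norm $O(\Lambda^{-1})$, and
\[\mathcal R:=i\dot\Xi-(\omega+V)\Xi-\Xi(\omega+V)-\Xi W^*\Xi-W=O(L^{-10}).\]
Put $y=v-\Xi\overline v$, $\mathfrak h=\omega+V+\Xi W^*$ and $Q=1-\Xi\Xi^*$. Direct calculation gives
\[i\dot y=\mathfrak hy-\mathcal R\overline v,\qquad i\dot Q=\mathfrak hQ-Q\mathfrak h^*+O(\|\mathcal R\|).\]
Hence $\frac d{ds}\langle y,Q^{-1}y\rangle=O(L^{-10})\|y\|^2$. Since $T\leq L^4$ and $\langle y,Q^{-1}y\rangle\sim\|v\|^2$, the claim follows.
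\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
The difference $u-U$ solves the linearized equation with negligible data, a negligible source, and terms that are at least quadratic in $u-U$. Since $H^d$ is an algebra, Lemma \ref{stab} and a continuity argument show that on $E$ the solution $u$ exists on $[0,\tau T]$, and $u-U$ is negligible in $H^d$.

Let $F_i^U$ be the observables computed from $U$. All moments of order at most $2r$ of $F(t_i,\varphi_i)$ and of $F_i^U$ are bounded by a power of $L$ that does not depend on $A$. This follows from mass conservation and Proposition \ref{key}(1). As $A$ is large, the two joint cumulants differ by $o(1)$.

Expand $\kappa_r(F_1^U,\dots,F_r^U)$ as a polynomial in $w_*$. The terms of degree $>K$ are negligible by Proposition \ref{key}(1). The terms of degree $\leq K$ are those of the formal cumulant, and they add up to $N(f_L(w_*)+o(1))$ by Proposition \ref{key}(3).
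\end{proof}

\begin{proof}[Proof of Corollary \ref{clt}]
Let $'$ denote $\partial_{\lambda_j}$. Differentiating $\Ic$ and using \eqref{ham}, we get
\begin{equation}\label{dI}
\partial_{\lambda_j}\Ic=\langle n^\lambda(0),p'(0-)\rangle+\int_0^\tau\partial_t\langle n^\lambda,p'\rangle\,dt=\int\varphi_j\,n^\lambda(t_j)\,dk,
\end{equation}
where the time integral omits the jumps. At $\lambda=0$ we have $p'=\varphi^{(j)}\mathbf 1_{t\leq t_j}$. The function $n'$ solves the linearized \eqref{wke} with data $\nin^2\varphi^{(j)}(0)$, and with a source whose pairing with $\varphi$ is $2\pi\int n_1n_2n_3n_4\,\Delta\varphi\,\Delta p'\,d\mu$. Pairing $n'$ with $\varphi^{(i)}$ gives the stated covariance. By \eqref{cumlimit}, the normalized cumulants of order $r\geq3$ are $O(L^{d-dr/2})$.
\end{proof}

\section{Counting and oscillatory sums}\label{arith}
\subsection{The genericity condition}
Let $\theta_0=\min(\gamma-1,2-\gamma)/10$, and let $\|\cdot\|$ denote the distance to $\Zb^d$.

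\begin{lem}\label{generic}
For almost every $\beta$, the following hold for all $M\in2^{\mathbb N}$.
\begin{enumerate}
\item For every $\varepsilon>0$ and $M^{-3}\leq\sigma_0\leq M^3$,
\[\int_{\sigma_0}^{2\sigma_0}\sum_{m\in\Zb^d,\,|m|\leq M}\langle M\|\sigma\beta m\|\rangle^{-d-1}d\sigma\lesssim_\varepsilon M^\varepsilon\sigma_0\big(1+(M\sigma_0)^{-d}\big).\]
\item For $m\in\Zb^d$ with $0<|m|\leq M$, and any $a\in\Rb$,
\[\#\{x\in\Zb^d:|x|\leq M,\ |x\cdot\beta m-a|\leq M^{2-2\gamma+\theta_0}\}\lesssim M^{d-\gamma-\theta_0}.\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $\beta$ be uniform in a small ball of positive definite matrices. For $m\neq0$, the vector $\beta m/|m|$ has bounded support and bounded density, uniformly in $m$. The summand in (1) thus has expectation $O(M^{-d}+(M\sigma|m|)^{-d})$. Summing in $m$, and applying Markov's inequality and Borel--Cantelli over dyadic $M$ and $\sigma_0$, proves (1).

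For (2), put $\xi=\beta m$, $\delta=M^{2-2\gamma+\theta_0}$ and $X=M^{2-\gamma-\theta_0}$. Choose $i$ with $|\xi_i|$ maximal. Suppose the count exceeds a large multiple of $M^{d-2}X$. For each $j\neq i$, we freeze the other $d-2$ coordinates and take differences of solutions. This shows that the lattice
\[\{(x_j,\xi_ix_i+\xi_jx_j):x_i,x_j\in\Zb\}\]
has at least $X$ points in $[-2M,2M]\times[-2\delta,2\delta]$. These points are collinear, since otherwise their number would be $O(M\delta/|\xi_i|)=o(X)$. Hence there are integers $x_i$ and $0<|x_j|\lesssim M/X$ with $|\xi_ix_i+\xi_jx_j|\lesssim\delta/X$.

Given $\xi_i$, this confines $\xi_j/|m|$ to a set of measure $O(M\delta X^{-2}|m|^{-1})=O(M^{-1+3\theta_0}|m|^{-1})$. It must happen for all $j\neq i$. Summing in $m$, the failure probability is $O(M^{1-(d-1)(1-3\theta_0)})$, which is summable over dyadic $M$.
\end{proof}

From now on $\beta$ is fixed as in Lemma \ref{generic}. Define
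\[\Tc_s(f_1,f_2,f_3)(k)=\int e^{2isx\cdot\beta y}f_1(k+x)f_2(k+x+y)f_3(k+y)\,dxdy,\]
and define $\Tc_s^L$ by replacing the integral with $N^{-2}\sum_{x,y\in\Zb_L^d}$. Note that $2x\cdot\beta y=-\Delta\omega$.

\begin{lem}\label{count}
There is $\theta=\theta(d,\gamma)>0$, with $\mf^{-1}+T/N\leq L^{-\theta}$, such that the following hold. All vectors lie in $\Zb_L^d$ and have size $O(\Lambda)$, and $a\in\Rb$ is arbitrary.
\begin{enumerate}
\item Given one of $k_1,\dots,k_4$, the system $\Delta k=0$, $|T\Delta\omega-a|\lesssim1$ has $\prec\mf^2$ solutions.
\item Given two of them, it has $\prec\mf L^{-\theta}$ solutions, unless the given vectors are equal and have opposite signs in $\Delta k$.
\item Let $f_1,f_2,f_3$ be bounded by $1$ and supported in $|k|\leq2\Lambda$, and let two of them be bounded in $C^{d+1}$. Then $\int_{\ell\leq|s|\leq\tau T}|\Tc_s^L(f_1,f_2,f_3)(k)|\,ds\prec L^{-\theta}$.
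\end{enumerate}
\end{lem}
\begin{proof}
Let $\wf(s)=N^{-1}\sum_{|x|\lesssim\Lambda}\langle\operatorname{dist}(s\beta x/\pi,L\Zb^d)\rangle^{-d-1}$. Clearly $\wf\prec1$. Lemma \ref{generic}(1), with $M\sim L\Lambda$ and $\sigma=s/(\pi L^2)$, gives
\[\int_S^{2S}\wf(s)\,ds\prec S/N+S^{1-d}\qquad(1\leq S\lesssim T).\]
Let $\phi$ and $\phi_x$ be bounded in $C^{d+1}$ and supported in a ball of radius $O(\Lambda)$. Poisson summation gives the first bound below, and squaring the sum gives the second, for any $\xi\in\Rb^d$:
\begin{equation}\label{weyl}
N^{-2}\sum_x\Big|\sum_ye^{2isx\cdot\beta y}\phi_x(y)\Big|\prec\wf(s),\qquad\Big|N^{-1}\sum_ve^{is\omega(v)+i\xi\cdot v}\phi(v)\Big|^2\prec\wf(s).
\end{equation}
Majorizing an indicator function by the Fej\'er kernel, we obtain for $1\leq S\lesssim T$
\begin{equation}\label{pairs}
\#\{(x,y):|x\cdot\beta y-a|\lesssim S^{-1}\}\prec\frac{N^2}S\int_0^S\wf\,ds\prec\frac{N^2}S.
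\end{equation}
With $S=T$ this proves (1).

In (2), suppose first that the two unknown vectors have the same sign. Their sum is fixed, so the constraint has the form $2\omega(v)+\xi\cdot v=a'+O(T^{-1})$. In the same way, the count is
\[\prec NT^{-1}\int_0^T\wf(2s)^{1/2}ds\prec N/T+N^{1/2}.\]
This is enough because $\gamma<d/2$. If the unknown vectors have opposite signs, their difference is fixed and nonzero. The constraint is then linear, and Lemma \ref{generic}(2) applies.

In (3), if $f_1$ or $f_3$ is the rough input, then $|\Tc_s^L|\prec\wf(s)$ by \eqref{weyl}. If it is $f_2$, put $x_+=x+y$ and $v=(y-x)/2$, so that $x\cdot\beta y=\omega(x_+)/4-\omega(v)$. Write $f_1$ and $f_3$ as Fourier integrals, whose densities have $L^1$ norms $\prec1$, and insert a smooth cutoff in $v$. For each of the $2^d$ classes of $x_+/2$ modulo $\Zb_L^d$, the sum then factors. The normalized sum in $v$ is $\prec\wf(2s)^{1/2}$. The other factor is $N^{-1}\sum_{x_+}g(x_+)e^{is\omega(x_+)/2}$ with $|g|\leq1$. Its squared $L^2(S,2S)$ norm is
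\[\lesssim SN^{-2}\#\{(x,x'):|(x-x')\cdot\beta(x+x')|\lesssim S^{-1}\}\prec1,\]
by \eqref{pairs}. In all cases $\int_S^{2S}|\Tc_s^L|\,ds\prec(S/N)^{1/2}+S^{-1}$, and we sum over dyadic $S$.
\end{proof}

\subsection{Short time differences}
For even $m\geq D$, let $\Bc^m=W^{m,\infty}(\Rb^d)$. Let $\Dc^m$ consist of the functions whose derivatives up to order $m$ are $O(\langle k\rangle^{-m})$. We also set $\Bc^0=L^\infty$ and $\Dc^0=\langle k\rangle^{-D}L^\infty$.

\begin{lem}\label{near}
If two inputs lie in $\Dc^m$ and the third in $\Bc^m$, then $\|\Tc_s\|_{\Bc^m}\lesssim\langle s\rangle^{-d/2}$. If all three lie in $\Dc^m$, the same bound holds in $\Dc^m$. For $m=0$ we require that two of the inputs lie in the corresponding spaces with $m=D$. For $m\in\{0,D\}$ the same holds for $\Tc_s^L$, if $|s|\leq\ell$ and the inputs are supported in $|k|\leq2\Lambda$.
\end{lem}
\begin{proof}
Derivatives in $k$ distribute over the inputs by the Leibniz rule. So do monomials in $k=k_1-k_2+k_3$. It therefore suffices to bound $|\Tc_s|$ when two inputs have $d+1$ bounded derivatives, and two inputs are $O(\langle k\rangle^{-d-1})$ together with any derivatives that are used.

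The integral converges absolutely, so assume $|s|\geq1$. If $f_1$ is the rough input, integration by parts in $y$ gives $\int\langle sx\rangle^{-d-1}dx\lesssim|s|^{-d}$. The case of $f_3$ is symmetric. If $f_2$ is rough, use the variables $(x_+,v)$ above and the dispersive estimate
\[\Big|\int e^{-2is\omega(v)}\phi(v)\,dv\Big|\lesssim|s|^{-d/2}\|\phi\|_{W^{d+1,1}}.\]
The result is integrable in $x_+$.

For $\Tc_s^L$, replace the inner sum by an integral. The error is $\prec\ell/L$, which is much smaller than $\ell^{-d/2}$. The outer sum obeys the same bound as the outer integral.
\end{proof}

\section{Replicas and molecules}\label{dyson}
\subsection{Replicas and response fields}
Fix $R\geq1$ and parameters $z,\xi\in\mathbb C^R$. Replace $[0,\tau]$ by a uniform grid of $Z=\lfloor e^{(\log L)^4}\rfloor$ points with step $h$, and round the $t_j$ to the grid. Integrals in $t$ now mean $h\sum_t$.

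For $1\leq\rho\leq R$ and $|k|\leq2\Lambda$, let $(a^\rho_k,b^\rho_k)$ solve the explicit Euler scheme for \eqref{ak} and its conjugate equation. In these equations $\overline a$ is replaced by the independent unknown $b$, both couplings are $z_\rho$, and $\epsilon$ is multiplied by $\prod_{j=1}^4\chi(k_j/\Lambda)$. The data are
\[a_k^\rho(0)=\chi(k/B)\sqrt{\nin(k)}\,\eta_k+\xi_\rho\langle k\rangle^{-D/2-1}\eta_k',\]
where $\eta'$ is an independent copy of $\eta$. The data $b_k^\rho(0)$ are the same with $\eta,\eta'$ conjugated. Thus their covariance is
\[\cin^{\rho\rho'}=\chi(k/B)^2\nin+\xi_\rho\xi_{\rho'}\langle k\rangle^{-D-2}.\]

Besides the \emph{fields} $a,b$, we introduce formal \emph{responses} $\hat a,\hat b$. We give $a,\hat b$ the charge $+$ and $b,\hat a$ the charge $-$, and denote all these variables by $\Phi$. Let $\langle\cdot\rangle_0$ be the Wick functional whose only nonzero pairings are
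\[\langle a_k^\rho(t)b_k^{\rho'}(t')\rangle_0=\cin^{\rho\rho'}(k),\qquad\langle a_k^\rho(t)\hat a_k^\rho(t')\rangle_0=\langle b_k^\rho(t)\hat b_k^\rho(t')\rangle_0=\mathbf1_{t>t'}.\]
Call this covariance $G_0$. With all variables at time $t$ and in replica $\rho$, define
\begin{multline}\label{vertex}
\mathcal V=\sum_\rho\frac{-iz_\rho}{2\mf}\int dt\sum_{\Delta k=0}\epsilon\prod_{j=1}^4\chi(k_j/\Lambda)\,e^{-iTt\Delta\omega}\\
\times\big[a_1a_3(\hat a_2b_4+b_2\hat a_4)-(\hat b_1a_3+a_1\hat b_3)b_2b_4\big].
\end{multline}
For any polynomial $f$ in the fields, $\Eb f=\langle fe^{\mathcal V}\rangle_0$ as formal series in $z$. Indeed, a response at time $t'$ differentiates the fields at all times $t>t'$. By Taylor's formula, the factor of $e^{\mathcal V}$ at time $t'$ adds the Euler increment to those fields. We apply this from the last time to the first.

Define the source $P$ by $\frac12\Phi P\Phi=\sum_j\lambda_j\sum_k\varphi_j(k)a_k^1(t_j)b_k^1(t_j)$, and the formal series
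\[G=\frac{\langle\Phi\Phi\,e^{\mathcal V+\Phi P\Phi/2}\rangle_0}{\langle e^{\mathcal V+\Phi P\Phi/2}\rangle_0}.\]
By conservation of charge and momentum, $G$ only pairs opposite charges with the same $k$. We call any matrix function $H(t,t',k)$ with this property a \emph{kernel}. Kernels are multiplied as integral operators in time, pointwise in $k$. The kernels $G_0,P,G$ are symmetric under the exchange of their two ends.

\subsection{The Dyson equation}
A \emph{molecule} $\Mb$ is a connected multigraph whose vertices (\emph{atoms}) have four half-edges each. Of these, $J\geq2$ are labelled external legs, and the others are joined into \emph{bonds}. The amplitude $\Ac_\Mb[G]$ is obtained by placing the symmetric tensor $\partial_\Phi^4\mathcal V$ at each atom and $G$ on each bond, contracting, and dividing by the number of automorphisms fixing the legs.

A set of atoms is a \emph{two-point set} if exactly two half-edges leave it, counting legs. We say $\Mb$ is \emph{prime} if it has no two-point set, except for the set of all atoms when $J=2$. The skeleton expansion \cite{LW,LL} states that, as formal series,
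\begin{equation}\label{dys}
G=G_0+G_0(P+\Sigma[G])G,\qquad\Sigma[G]=\sum_{\Mb\text{ prime},\,J=2}\Ac_\Mb[G].
\end{equation}
It also states that for $J\geq4$ the connected $J$-point function is $\sum_{\Mb\text{ prime}}\Ac_\Mb[G]$, with a factor $G$ attached to each leg.

We recall the reason. Absorb $P$ into $G_0$, expand by Wick's rule, and for $J=2$ cut the graphs at their bridges. Every nonempty set of atoms has a positive even number of outgoing half-edges. By submodularity of this number, the union of two intersecting or adjacent two-point sets is again a two-point set. In a bridgeless graph with $J=2$, a proper two-point set contains no leg. So the maximal proper two-point sets are disjoint and non-adjacent. Every graph therefore arises in exactly one way by inserting two-point graphs into the bonds and legs of a prime molecule. Counting labelled graphs gives the stated weights.

There are two special prime molecules with $J=2$: one atom with a loop, and two atoms joined by a triple bond. No other prime molecule contains a loop or a triple bond. We write the amplitude of the triple bond as $\Me[G]=\Me[G,G,G]$, with $\Me$ symmetric and trilinear. Put $\chi_\Lambda=\chi(\cdot/\Lambda)^2$. Each entry of $\Me[H_1,H_2,H_3](t,t',k)$ is a linear combination, with bounded coefficients, of expressions
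\begin{equation}\label{melon}
T\chi_\Lambda(k)\,\Tc^L_{\pm T(t-t')}(\chi_\Lambda f_1,\chi_\Lambda f_2,\chi_\Lambda f_3)(k),
\end{equation}
with a factor $\epsilon^2$ inserted in the sum. Here $f_1,f_2,f_3$ are entries of the three kernels at $(t,t')$, in some order. The \emph{near part} $\Me_0$ is defined by dropping $\epsilon^2$ and restricting to $T|t-t'|\leq\ell$.

\section{The leading molecule}\label{leading}
In this section we solve \eqref{dys} with $\Sigma$ replaced by $\Me_0$. The variable $k$ ranges over $\Rb^d$.

\subsection{Spaces of kernels}
An entry of $G$ has type $\tc$ if both ends are fields, and type $\td$ if both are responses. A mixed entry has type $\tr$ if the field is strictly later than the response, and type $\ta$ otherwise. We call $G$ \emph{causal} if its entries of types $\ta$ and $\td$ vanish.

For a self-energy $S$, such as $\Me_0[G]$ or $P$, we classify entries by their two legs. The type is $\sigma$ for two responses and $\nu$ for two fields. A mixed entry has type $\Gamma^+$ if the response is strictly later, and $\Gamma^-$ otherwise. Each atom has exactly one response, so the three bonds in an entry of $\Me$ have the following types:
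\begin{equation}\label{types}
\sigma:\ \tc\tc\tc,\qquad\Gamma^+:\ \tr\tc\tc,\qquad\Gamma^-:\ \ta\tc\tc,\qquad\nu:\ \td\tc\tc,\ \tr\ta\tc\text{ or }\ta\ta\tc.
\end{equation}
We measure entries of types $\tc,\ta,\sigma,\Gamma^-$ in $\Dc^m$, and the others in $\Bc^m$. Denote the resulting norm by $|\cdot|_m$, and set
\[\|G\|_{\Xc^m}=\sup_{t,t'}|G(t,t')|_m,\qquad\|S\|_{1,m}=\iint|S(t,t')|_m\,dtdt'.\]
A product $GSG'$ of three non-decaying entries has type $\tr$ or $\td$. Hence
\begin{equation}\label{prod}
\|GSG'\|_{\Xc^m}\lesssim\|G\|_{\Xc^m}\|S\|_{1,m}\|G'\|_{\Xc^m}.
\end{equation}
By \eqref{types} and Lemma \ref{near}, for $m\in\{0,D\}$,
\begin{equation}\label{m0}
|\Me_0[H,G,G'](t,t')|_m\lesssim T\langle T(t-t')\rangle^{-d/2}|H(t,t')|_m\|G\|_{\Xc^D}\|G'\|_{\Xc^D}.
\end{equation}

\begin{lem}\label{volterra}
Let $G$ be causal and bounded in $\Xc^D$, and let $m\in\{0,D\}$. There is a norm on $\Xc^m$, uniformly equivalent to the original one and depending only on the bound for $G$, in which $H\mapsto3G\Me_0[H,G,G]G$ has norm at most $1/4$.
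\end{lem}
\begin{proof}
Write $H=H^++H^-$, where $H^+$ contains the types $\tc,\tr$ and $H^-$ the types $\ta,\td$. Let $S=3\Me_0[H,G,G]$. We write $(t,t')$ for the times of the output and $(s,s')$ for those of $S$.

By \eqref{types}, $H^+$ contributes only to the types $\sigma,\Gamma^+$ of $S$. The later leg of such an entry is a response, and $G$ joins it to a later field. The output thus has type $\tc$ or $\tr$, and $\max(t,t')>\max(s,s')$.

Now consider an output of type $\ta$ or $\td$. Its later end is a response, which $G$ joins to a later field of $S$. So $\max(s,s')>\max(t,t')$. The entry of $S$ involved has type $\nu$ or $\Gamma^-$, so it depends only on $H^-$.

The operator is therefore block triangular, and its diagonal blocks are Volterra operators in the variable $\max(t,t')$. Use the norm
\[\sup e^{-M\max(t,t')}|H^+|_m+M'\sup e^{M\max(t,t')}|H^-|_m.\]
By \eqref{m0}, the operator norm is at most $C/M+C_M/M'$. Choose $M$ and then $M'$ large.
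\end{proof}

\subsection{The limit system}
In this subsection time is continuous. A symmetric kernel is determined by its block with rows $(a,\hat b)$ and columns $(b,\hat a)$. Given $R\times R$ matrix functions $c(k)$ and $p(k)$, consider the blocks
\[G_>=\begin{pmatrix}1\\p\end{pmatrix}\begin{pmatrix}c&1+cp\end{pmatrix},\qquad G_<=\begin{pmatrix}c\\1+pc\end{pmatrix}\begin{pmatrix}1&p\end{pmatrix}.\]
Insert in \eqref{melon} the kernel equal to $G_>$ for $t>t'$ and to $G_<$ for $t<t'$. Replace $\Tc^L$ by $\Tc$, and integrate over $t-t'\in\Rb$. This gives a symmetric matrix $S^0$, whose block with rows $(b,\hat a)$ and columns $(a,\hat b)$ we write as $\left(\begin{smallmatrix}\nu&\Gamma'\\\Gamma&\sigma\end{smallmatrix}\right)$. By Lemma \ref{near}, its entries are polynomials in $(c,p)\in\Dc^m\times\Bc^m$, bounded uniformly in $\Lambda$, with $\sigma\in\Dc^m$ and $\nu,\Gamma,\Gamma'\in\Bc^m$. Also $\nu=0$ when $p=0$. Consider the system
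\begin{equation}\label{cp}
\begin{gathered}
\dot c=(\Gamma+\sigma p)c+c(\Gamma'+p\sigma)+\sigma,\qquad-\dot p=\nu+\Gamma'p+p\Gamma+p\sigma p,\\
c(0)=\cin\big(1+p(0-)c(0)\big),\qquad p(\tau+)=0,
\end{gathered}
\end{equation}
where $p^{11}(t_j-)-p^{11}(t_j+)=\lambda_j\varphi_j$ and the other entries of $p$ do not jump.

We compute $S^0$ in two cases, omitting the cutoffs $\chi_\Lambda$. Put $\mathfrak d^\pm=\int_0^\infty e^{\pm is\Delta\omega}ds$, so that $\mathfrak d^++\mathfrak d^-=2\pi\dirac(\Delta\omega)$. The integrals below are over $k_1-k_2+k_3=k$.

First let $R=1$, and define
\[\tilde p=p_1-p_2+p_3,\qquad q_0=c_1c_2c_3,\qquad q_1=q_0\big(\tilde p+c_1^{-1}-c_2^{-1}+c_3^{-1}\big).\]
The kernels $G_\gtrless$ have rank one. Contracting three bonds therefore amounts to replacing (field, response) by $(1,p)$ at the later atom, and by $(c,1+cp)$ at the earlier one. From \eqref{vertex} we get
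\[b\nu a+\hat a\Gamma a+b\Gamma'\hat b+\hat a\sigma\hat b=2z^2\!\int\big[\mathfrak d^-(\tilde pb-\hat a)(q_1a-q_0\hat b)+\mathfrak d^+(\tilde pa-\hat b)(q_1b-q_0\hat a)\big].\]
Consequently
\[\dot c=4\pi z^2\!\int\dirac(\Delta\omega)\big(q_0-cq_1+2pcq_0-\tilde pcq_0\big),\qquad-\dot p=4\pi z^2\!\int\dirac(\Delta\omega)(\tilde p-p)(q_1-pq_0).\]
For $z=1$ these are the equations \eqref{ham}.

Next let $R$ be arbitrary and $p=0$. The same calculation shows that $\Gamma$ and $\Gamma'$ are diagonal, with
\[\Gamma^{\rho\rho}=-2z_\rho^2\int\mathfrak d^-q_1[c^{\rho\rho}],\qquad\sigma^{\rho\rho'}=4\pi z_\rho z_{\rho'}\int\dirac(\Delta\omega)\,c_1^{\rho\rho'}c_2^{\rho'\rho}c_3^{\rho\rho'}.\]
The formula for $\Gamma'$ has $\mathfrak d^+$ in place of $\mathfrak d^-$.

\begin{lem}\label{limit}
There is a neighborhood of $[0,1]^R\times\{0\}\times\{0\}$ in the variables $(z,\xi,\lambda)$, independent of large $L$, on which \eqref{cp} has a holomorphic solution. It is uniformly bounded in $\Dc^{D+2}\times\Bc^{D+2}$, and $p=O(|\lambda|)$. Likewise, \eqref{ham} has a unique solution near $(n,0)$ in this space for small $\lambda$. For $R=1$, $z=1$ and $\xi=0$, we have $c(t_j)\to n^\lambda(t_j)$ in $L^1$ as $L\to\infty$.
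\end{lem}
\begin{proof}
First take $z\in[0,1]^R$ and $\xi=\lambda=0$, and omit both cutoffs. Then $p=0$ and $c^{\rho\rho}(t)=n(z_\rho^2t)$. This determines $\Gamma$ and $\Gamma'=\overline\Gamma$. With $e_\rho(t,s)=\exp\int_s^t\Gamma^{\rho\rho}$, the entries solve
\[c^{\rho\rho'}(t)=e_\rho(t,0)\overline{e_{\rho'}(t,0)}\,\nin+\int_0^te_\rho(t,s)\overline{e_{\rho'}(t,s)}\,\sigma^{\rho\rho'}(s)\,ds.\]
We solve for the off-diagonal entries by Picard iteration, starting from $0$. By Cauchy--Schwarz and the same formula for the diagonal entries, every iterate satisfies
\[|c^{\rho\rho'}|^2\leq c^{\rho\rho}c^{\rho'\rho'}.\]
Since $\dirac(\Delta\omega)$ is a positive measure, Lemma \ref{near} applied to $\langle k\rangle^{-m}$ shows that $\sigma$ is a bounded trilinear map on $\langle k\rangle^{-m}L^\infty$. So the iterates converge on $[0,\tau]$. Their derivatives in $k$ satisfy linear Volterra inequalities, by induction on the order. The solution is thus bounded in every $\Dc^m$.

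When $p=0$, the cutoffs $\chi_\Lambda$ have no effect on the equation for $c$ if $c$ is supported in $|k|\leq\Lambda/3$. The solution just found is within $O(\Lambda^{-1})$ of such a function in $\Dc^{D+2}$. So it solves \eqref{cp} with cutoffs, up to an error $o(1)$. Continuous dependence for ordinary differential equations in $\Dc^{D+2}$ gives the result for $\lambda=0$, small $\xi$, and $z$ near $[0,1]^R$.

The right side of the equation for $p$ vanishes at $p=0$, for every $c$. The linearization at $\lambda=0$ is therefore triangular: one solves backward for $p$ and then forward for $c$. The implicit function theorem gives the solution for small $\lambda$, uniformly in $L$, with or without cutoffs.

Finally, by Arzel\`a--Ascoli and dominated convergence, every subsequential limit as $L\to\infty$ solves \eqref{ham}. Uniqueness identifies the limit.
\end{proof}

Let $\mathcal U,\mathcal U'$ equal the identity at $t=t'$, and solve $\partial_t\mathcal U=(\Gamma+\sigma p)\mathcal U$ and $-\partial_t\mathcal U'=(\Gamma'+p\sigma)\mathcal U'$. Define a symmetric kernel $G^0$ by the block
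\[\begin{pmatrix}1\\p\end{pmatrix}\!(t)\ \mathcal U(t,t')\begin{pmatrix}c&1+cp\end{pmatrix}(t')\quad(t>t'),\qquad
\begin{pmatrix}c\\1+pc\end{pmatrix}\!(t)\ \mathcal U'(t,t')\begin{pmatrix}1&p\end{pmatrix}(t')\quad(t<t').\]
On the lines $t=t'$, $t=t_j$ and $t'=t_j$, we take the limit in which the times of responses decrease to their values. This matches the convention $\mathbf 1_{t>t'}$ in $G_0$. The kernel $G^0$ is bounded and piecewise Lipschitz in time, with values in the spaces of index $D+2$. It is causal when $\lambda=0$.

We claim that, in continuous time,
\begin{equation}\label{g0}
G^0=G_0+G_0\big(P+\dirac(t-t')S^0(t)\big)G^0.
\end{equation}
In terms of the two rows $X_0,X_1$ of the block, this equation says that
\[\partial_tX_0=\Gamma X_0+\sigma X_1,\qquad-\partial_tX_1=\nu X_0+\Gamma'X_1,\qquad X_0(0)=\cin X_1(0-),\qquad X_1(\tau+)=0.\]
It also prescribes a jump $G_>-G_<=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ at $t=t'$, and a jump of $X_1$ at $t_j$ equal to the jump of $p$ times $X_0$. All of these follow from \eqref{cp} by substitution. The other block is treated by transposition.

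\subsection{The near equation}
We return to the grid. Write $\Gc(S)=(1-G_0S)^{-1}G_0$, which is symmetric when $S$ is. Whenever the series converges,
\begin{equation}\label{res}
\Gc(S+S')=\sum_{j\geq0}\Gc(S)\big(S'\Gc(S)\big)^j.
\end{equation}

\begin{prop}\label{g1}
After shrinking the range of $\lambda$, there is a symmetric kernel $G^1=\Gc(P+\Me_0[G^1])$, holomorphic in $(z,\xi,\lambda)$, with $\|G^1-G^0\|_{\Xc^D}=o(1)$ uniformly. The operator $\Lc H=3G^1\Me_0[H,G^1,G^1]G^1$ satisfies $\|\Lc^j\|_{\Xc^0\to\Xc^0}\lesssim2^{-j}$.
\end{prop}
\begin{proof}
Let $S=P+\Me_0[G^0]$. We first show that $\mathcal E=G^0-G_0-G_0SG^0$ is $o(1)$ in $\Xc^D$. In the term $\iint G_0(t,s)\Me_0[G^0](s,s')G^0(s',t')$, we have $|s-s'|\leq\ell/T$. Replacing $\Tc^L$ by $\Tc$ costs $\prec\ell^2/L$. Discard those $s$ within $2\ell/T$ of $0$, $\tau$, $t'$ or some $t_j$. For the other $s$, replace $G^0(s,s')$ by $G_\gtrless(s)$ and $G^0(s',t')$ by $G^0(s,t')$. These changes cost $O(\ell/T)$, by \eqref{m0}. Removing the restriction on $s-s'$ costs $O(\ell^{-1/2})$, and the Riemann sums in time cost $O(hL^C)$. The result is the corresponding term of \eqref{g0}.

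When $\lambda=0$, $S$ has only the types $\sigma$ and $\Gamma^+$. In the chain $(G_0S)^jG_0$, the times then first decrease and afterwards increase. By \eqref{m0}, this chain is $O(C^j/\lfloor j/2\rfloor!)$, so $\Gc(S)$ is bounded in $\Xc^D$. For small $\lambda$, $S$ changes by $O(|\lambda|)$ in $\|\cdot\|_{1,D}$, and \eqref{res} applies. Moreover
\[G^0-\Gc(S)=(1+\Gc(S)S)\mathcal E=o(1).\]

The map $G\mapsto\Gc(P+\Me_0[G])$ is thus holomorphic and bounded on a fixed ball around $G^0$ in $\Xc^D$, and it moves $G^0$ by $o(1)$. Its derivative at $G^0$ is within $O(|\lambda|)+o(1)$ of the operator in Lemma \ref{volterra} for the causal kernel $G^0|_{\lambda=0}$. So it is a contraction on a smaller ball, in the norm of that lemma. The same comparison in $\Xc^0$ gives the bound for $\Lc$.
\end{proof}

\section{The remaining molecules}\label{rest}
\subsection{Fourier norms and ladders}
From now on $k\in\Zb_L^d$ and $|k|\leq2\Lambda$. Identify the time grid with $\Zb/Z\Zb$, and expand $H(t,t')=\sum_{e,e'}\widehat H(e,e')e(t)e'(t')$ in characters. Define
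\[\|H\|_W=\sum_{e,e'}\max|\widehat H(e,e')|,\qquad|S|_*=\max_{e,e'}\max\Big|\iint S(t,t')e(t)e'(t')\,dtdt'\Big|,\]
where the inner maxima are over $k$ and all matrix entries. Then
\[\|HSH'\|_W\lesssim\|H\|_W|S|_*\|H'\|_W,\qquad|S|_*\lesssim\|S\|_{1,0},\qquad\|H\|_{\Xc^0}\prec\|H\|_W.\]
Summing geometric series gives $\|\mathbf1_{t>t'}\|_W\lesssim\log Z\prec1$. With $S_1=P+\Me_0[G^1]$, we have $G^1=G_0+G_0(S_1+S_1G^1S_1)G_0$. Hence $\|G^1\|_W\prec1$, and this remains true if the maximum in $k$ is replaced by the $C^{d+1}$ norm.

When all bonds at an atom are expanded in characters, its time integral becomes
\begin{equation}\label{window}
\Big|\int e^{-iTt\Delta\omega}e(t)\,dt\Big|\lesssim\langle T\Delta\omega-a_e\rangle^{-1},
\end{equation}
where $a_e\in\Rb$ depends only on $e$. Since $T\Delta\omega=O(L^C)$, we can bound this by a combination of indicators of \emph{windows} $|T\Delta\omega-a|\leq1$. The coefficients have total mass $O(\log L)$.

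\begin{lem}\label{ladder}
We have
\begin{equation}\label{mel}
|\Me[H_1,H_2,H_3]|_*\prec\prod_j\|H_j\|_W,\qquad|(\Me-\Me_0)[H,G^1,G^1]|_*\prec L^{-\theta}\|H\|_W.
\end{equation}
Also $\|\Lc^j\|_{W\to W}\prec2^{-j}$. If $\|G-G^1\|_W\leq L^{-\theta/2}$, then $\Lc_GH:=3G\Me[H,G,G]G$ satisfies $\|\Lc_G^j\|_{W\to W}\prec1$, uniformly in $j$.
\end{lem}
\begin{proof}
Expand the inputs in characters. The first bound follows from \eqref{window} and Lemma \ref{count}(1). The second follows from Lemma \ref{count}(3); the terms with $\epsilon^2\neq1$ contribute $\prec T/N$.

By \eqref{m0}, $\Lc$ maps $\Xc^0$ to $W$ with norm $\prec1$. Proposition \ref{g1} then gives the bound for $\Lc^j$. By \eqref{mel}, $\|\Lc_G-\Lc\|_{W\to W}\prec L^{-\theta/2}$. So $\|(1-w\Lc_G)^{-1}\|_{W\to W}\prec1$ for $|w|\leq3/2$, and Cauchy's estimate gives the last claim.
\end{proof}

\subsection{The algorithm}
Let $\Mb$ be a prime molecule other than the two special ones. We delete its atoms and bonds in rounds. The \emph{degree} of an atom counts its remaining bonds. \emph{Cleaning} means deleting all bridges, and then all isolated atoms.

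We begin with a cleaning. Afterwards each component is bridgeless and has at least two atoms. We call such components \emph{blocks}. Every block contains an atom of degree $2$ or $3$. Two atoms of degree $3$ joined by a double bond are called \emph{twins}. In each round we delete an atom $v$ with its bonds, and then clean. We choose $v$ by the first of these rules that applies:
\begin{enumerate}
\item[(i)] $v$ has degree $2$;
\item[(ii)] $v$ has degree $3$ and no twin;
\item[(iii)] $v$ has a twin.
\end{enumerate}
A round is a \emph{rung} if rule (iii) is used and the cleaning deletes exactly one bridge and one atom, the twin $\tilde v$. In this case let $v'$ and $\tilde v'$ be the other neighbors of $v$ and $\tilde v$. If rule (iii) is used just after a rung, we choose to delete $v'$.

A maximal run of consecutive rungs is a \emph{ladder}. Let $n_2$ and $n_3$ be the numbers of rounds in which $v$ has degree $2$ and $3$. Let $n_0$ be the number of atoms deleted by cleaning.

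\begin{lem}\label{alg}
We have $n_3-n_0=1-J/2$, and $n_2\geq1$ if $J=2$. At most $C(n_2+J)$ atoms lie outside ladders, and there are at most $C(n_2+J)$ ladders. Within a ladder, the atoms $v',\tilde v'$ of each rung are the two atoms of the next rung.
\end{lem}
\begin{proof}
Deleting an atom of degree $2$ or $3$ does not disconnect a block. So it lowers the cycle rank by $1$ or $2$ respectively, while cleaning preserves the rank. The initial rank is $(n_0+n_2+n_3)+1-J/2$. Equating this with $n_2+2n_3$ gives the first claim.

If $J=2$, there is no initial bridge. If $J\geq4$, each piece left by the initial bridges has at least four outgoing half-edges. So there are at most $J$ pieces, and $O(J)$ atoms start with degree less than $4$.

After $v$ is deleted, the bridges of its block form a tree. The nodes of this tree are single atoms or new blocks. If the tree has more than one node, each leaf receives a bond from $v$. So there are at most three leaves.

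Suppose $v$ has degree $3$, so that all degrees are at least $3$. A single-atom node is either adjacent to $v$ or is the branch point of the tree, so there are at most four of them. A single-atom leaf receives two bonds from $v$, so there is at most one. Since there is no triple bond, at least one node is a block. Suppose exactly one node is a block and the tree has other nodes. Then the leaves are this block and a twin of $v$, and they use all three bonds of $v$. An intermediate node would be an atom of degree $2$, so there is none, and the round is a rung. Thus a round of degree $3$ is a rung, or has an empty cleaning, or increases the number of blocks.

Only rounds of degree $2$ can lower the number of blocks, and by at most one each. So the initial number of blocks, plus the sum of all increases, is at most $n_2$. In particular $n_2\geq1$ if $J=2$.

A round that produces $i$ blocks lowers the degree of at most $3+3i$ surviving atoms. A round that leaves an atom of degree $2$ is followed by a round of degree $2$. Hence at most $C(n_2+J)$ atoms ever have degree $2$ in a block. In a round of degree $2$ the tree is a path, so each atom removed by cleaning is adjacent to $v$ or had degree $2$. Altogether, at most $C(n_2+J)$ atoms are removed by cleaning outside rungs. Each rung contributes one to both $n_0$ and $n_3$. By the first claim, the number of other rounds is therefore at most $C(n_2+J)$. This gives both upper bounds.

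Finally, suppose a rung is followed by another. Before each of these two rounds, there is no atom of degree $2$ and every atom of degree $3$ has a twin. So $v'$ and $\tilde v'$ are distinct, and their degrees have just dropped from $4$ to $3$. The older atoms of degree $3$ are twins of one another, and twins are unique. Hence $v'$ and $\tilde v'$ are twins, and by our choice they form the next rung.
\end{proof}

\subsection{The estimate}
Extend $|\cdot|_*$ to amplitudes with $J$ legs, by testing the time of each leg against a character and taking the maximum over characters and external labels.

\begin{prop}\label{mol}
Let $G$ be symmetric with $\|G-G^1\|_W\leq L^{-\theta/2}$. Summing over prime molecules with $J$ legs and at most $RK$ atoms, and excluding the triple bond, we have
\[\sum_\Mb|\Ac_\Mb[G]|_*\prec L^{-\theta}\quad(J=2),\qquad\sum_\Mb|\Ac_\Mb[G]|_*\lesssim_J\Lambda^{CJ}\mf^{1-J/2}\quad(J\geq4),\]
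where $C$ depends only on $d$.
\end{prop}
\begin{proof}
In the molecule with a loop, $\epsilon\neq0$ forces all momenta to be equal. Its amplitude is thus $\prec\mf^{-1}$.

For any other $\Mb$, run the algorithm. Each ladder has two \emph{incoming} half-edges, which are legs or were deleted before its first rung. It also has two \emph{outgoing} bonds. Call the ladder \emph{degenerate} if the incoming half-edges have opposite charges and equal momenta. By conservation, this then holds at every rung, and otherwise it holds at none. We split the amplitude according to which ladders are degenerate.

Expand in characters every bond that is not interior to a degenerate ladder, at a cost $\|G\|_W\prec1$ per bond. Sum and integrate over the interior of each degenerate ladder. At every other atom apply \eqref{window}, and fix a window. Now take absolute values, and sum over the labels of the bonds in the reverse order of deletion. Each sum is estimated uniformly in the labels deleted earlier. Each atom carries a factor $O(\mf^{-1})$.

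\begin{itemize}
\item The momentum and charge of a bridge are determined by conservation. An atom deleted by cleaning contributes $O(\mf^{-1})$.
\item A round of degree $3$ contributes $\prec\mf^{-1}\mf^2=\mf$, by Lemma \ref{count}(1).
\item A round of degree $2$ contributes $\prec L^{-\theta}$, by Lemma \ref{count}(2). In the case excluded there, $\epsilon\neq0$ leaves only one solution.
\item For a rung in a nondegenerate ladder, we use a different bound. Add the constraints at its two atoms. The double bond cancels, and we obtain a window constraint on the four outer momenta. By Lemma \ref{count}(2), the two outgoing momenta have $\prec\mf L^{-\theta}$ choices. Given these, the double bond also has $\prec\mf L^{-\theta}$ choices. The rung thus contributes $\prec L^{-2\theta}$, including all its losses, and this is at most $1$.
\item Consider a degenerate ladder with $j$ rungs. Each double bond gives an automorphism of order two, and with this factor $1/2$ a rung acts as $H\mapsto3\Me[H,G,G]$. By duality, the sum of absolute values over the outgoing labels is at most
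\[\sup|3\Me[\Lc_G^{j-1}H,G,G]|_*.\]
The supremum is over kernels $H=f(k)e(t)e'(t')$, where the entries of $f$ are bounded by $1$. These have $\|H\|_W\leq1$, so the supremum is $\prec1$ by Lemma \ref{ladder}.
\end{itemize}

Rungs do not affect $n_3-n_0$. Lemma \ref{alg} therefore gives
\[|\Ac_\Mb[G]|_*\lesssim\Lambda^{C(n_2+J)}L^{-\theta n_2}\mf^{1-J/2}.\]
A molecule is determined by the lengths of its ladders, together with the graph obtained by contracting each ladder to a vertex with four labelled half-edges. So there are at most $(CRK)^{C(n_2+J)}\leq\Lambda^{n_2+J}$ molecules with a given $n_2$. Since $\varepsilon_1$ is small compared with $\theta$, we can sum over $n_2$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proofkey}
\subsection{The truncated Dyson equation}
Let $\Sigma'[G]$ be the sum of the amplitudes in Proposition \ref{mol} with $J=2$. We look for $G=G^1+H$, with $H$ symmetric, such that
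\begin{equation}\label{trunc}
G=\Gc(P+\Me[G]+\Sigma'[G]).
\end{equation}
Suppose $\|H\|_W\leq L^{-\theta/2}$, and put $S'=\Me[G]+\Sigma'[G]-\Me_0[G^1]$. By \eqref{mel} and Proposition \ref{mol},
\[\big|S'-3\Me_0[H,G^1,G^1]\big|_*\prec L^{-\theta},\qquad|S'|_*\prec L^{-\theta/2}.\]
By \eqref{res}, equation \eqref{trunc} becomes $H=(1-\Lc)^{-1}\mathcal Q(H)$, where $\mathcal Q$ is holomorphic and $\|\mathcal Q(H)\|_W\prec L^{-\theta}$. By Lemma \ref{ladder}, the right side maps the ball of radius $L^{-\theta/2}$ into the ball of radius $L^{-3\theta/4}$. By Cauchy's estimate it is a contraction on the smaller ball.

We obtain a solution $G$ with $\|G-G^1\|_W\prec L^{-\theta}$. It is holomorphic for $z\in\Oc^R$ and small $(\xi,\lambda)$, provided $\Oc$ is thin enough. Equation \eqref{dys} determines Taylor coefficients in $(z,\lambda)$ recursively. Hence $G$ agrees with the formal series of Section \ref{dyson} up to total order $RK$ in $z$. The same is true of the connected $J$-point functions, if they are computed from $G$ using molecules with at most $RK$ atoms.

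\subsection{Removing the grid and the cutoff}
A Taylor coefficient of order at most $RK$, of any moment of fixed degree, is a sum of $e^{O((\log L)^3)}$ iterated time integrals of exponentials. Their frequencies are $O(L^C)$. Passing from the Euler scheme to continuous time changes the coefficient by $he^{O((\log L)^3)}$, which is negligible.

Since $KB\ll\Lambda$, the cutoff $\chi(\cdot/\Lambda)$ does not affect $u_j$ or $Y_j\Pi_{\leq\Lambda/2}$ for $j\leq K$. We now substitute $z_\rho=\psi(w_\rho)$. The Taylor coefficients in $w$ of a function bounded on $\Oc^R$ are at most its supremum. Also, the coefficients of $b^\rho$ in $w_\rho$ and $\xi_\rho$ are the conjugates of those of $a^\rho$.

\subsection{The three estimates}
For (1), take $R=2q$, $\xi=\lambda=0$ and $\Lambda=L^{2\varepsilon_1^2}$. Consider the expected product of the solutions $u^\rho(s,x)$ for $\rho\leq q$ and the formal conjugate solutions for $\rho>q$. Its coefficient of $\prod_\rho w_\rho^j$ is $\Eb|u_j(s,x)|^{2q}$. This moment is a sum of products of connected functions.

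A two-point factor is $\prec1$. A factor with $J\geq4$ is a sum over $\prec(N\Lambda^d)^{J-1}$ external momenta, because momentum is conserved. By Proposition \ref{mol}, it is
\[\lesssim\Lambda^{CJ}N^{-J/2}N^{J-1}\mf^{1-J/2}=\Lambda^{CJ}T^{(J-2)/4}.\]
The whole moment is therefore $\lesssim(\Lambda^CT^{1/4})^{2q}$ on $\Oc^R$, which proves (1).

For (2), take $R=2$, $\lambda=0$ and $\Lambda=L^{\varepsilon_1}$. The coefficient of $\xi_1\xi_2w_1^jw_2^j$ in $\sum_k\Eb\,a_k^1(t)b_k^2(t)$ is $\prec N$. This coefficient is the expected squared $L^2$ norm of the $j$-th tangent coefficient, applied to the independent Gaussian vector $\langle k\rangle^{-D/2-1}\eta_k'$. Up to a factor $\Lambda^C$, it dominates the expected squared Hilbert--Schmidt norm of $Y_j\Pi_{\leq\Lambda/2}$.

For (3), take $R=1$ and $\xi=0$. As a formal series, the $\lambda_1$-derivative of the cumulant generating function is $\sum_k\varphi_1(k)G_{ab}(t_1,t_1,k)$. So we set
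\[f_L(w)=\partial_{\lambda_2}\cdots\partial_{\lambda_r}\Big|_{\lambda=0}N^{-1}\sum_k\varphi_1(k)G_{ab}(t_1,t_1,k),\qquad z=\psi(w).\]
By Proposition \ref{g1} and the bound on $G-G^1$, the normalized sum equals $\int\varphi_1c(t_1)\,dk+o(1)$, uniformly in $z\in\Oc$ and small $\lambda$. It is therefore bounded. At $z=1$ it converges to $\int\varphi_1n^\lambda(t_1)\,dk=\partial_{\lambda_1}\Ic(\lambda)$, by Lemma \ref{limit} and \eqref{dI}. Cauchy's formula in $\lambda$ gives (3). Choosing $\Oc$ thin enough for all three cases completes the proof. \qed

\section{Proof of Theorem \ref{jump}}\label{lastsec}
Choose a ball on which $\nin$ is bounded below, and a nonzero Schwartz function on $\Rb^d$ with Fourier support in this ball. The $L^4$ norm of its free evolution tends to zero, so it has a negative derivative at some time. Let $w_0$ be the free wave at that time. Then
\[e_0:=2\operatorname{Re}\langle\omega w_0,-i|w_0|^2w_0\rangle=-\tfrac12\tfrac d{ds}\big\|e^{-is\omega}w_0\big\|_{L^4}^4\Big|_{s=0}>0.\]
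Let $l=L/\lfloor L\alpha^{1/d}\rfloor$, which tends to infinity, and let $W=\sum_{y\in l\Zb^d}w_0(\cdot-y)$. The torus contains $(1+o(1))\alpha N$ of these bumps.

Let $\square_j$, $j\in\Zb^d$, be a smooth partition of frequency space into unit cubes, and put $\|f\|_{\mathfrak M}=\sum_j\langle j\rangle^2\|\square_jf\|_{L^\infty}$. This modulation space is an algebra, and it controls $W^{2,\infty}$. The group $e^{-is\omega}$ is bounded on it for $|s|\leq1$, because on each cube it is a translation composed with a uniformly smooth multiplier (see \cite{BGOR}). We have $\|W\|_{\mathfrak M}\lesssim1$ and $\|W\|_{H^2}^2\lesssim\alpha N$.

The symmetric set
\[E'=\{f:\|f\|_{\mathfrak M}\leq\log L,\ \|f\|_{H^2}^2\leq C'N\}\]
has Gaussian measure at least $1/2$, if $C'$ is large. The squared Cameron--Martin norm of $\alpha^{-1/2}W$ is $O(N)$. By the Cameron--Martin formula and Jensen's inequality, the event $u(0)\in\alpha^{-1/2}W+E'$ has probability at least $e^{-C_0N}$.

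On this event, $v=\alpha^{1/2}u$ solves $i\partial_sv=\omega v+|v|^2v$, with $\|v(0)-W\|_{\mathfrak M}=o(1)$ and $\|v(0)\|_{H^2}^2\lesssim\alpha N$. By contraction in $\mathfrak M$ and an energy estimate, $v$ exists on a fixed time interval, on which $\|v\|_{\mathfrak M}\lesssim1$ and $\|v\|_{H^2}^2\lesssim\alpha N$.

Let $\mathcal E(s)=\langle v,\omega v\rangle$, so that $\mathcal E'=2\operatorname{Re}\langle\omega v,-i|v|^2v\rangle$. At $s=0$, the terms containing $v(0)-W$ are $o(\alpha N)$, as we can put that factor in $W^{2,\infty}$. Hence $\mathcal E'(0)=(e_0+o(1))\alpha N$. Differentiating once more gives $|\mathcal E''|\lesssim\|v\|_{H^2}^2\lesssim\alpha N$. For a small fixed $s_0$ we conclude that
\[\mathcal E(s_0)-\mathcal E(0)\geq\tfrac12e_0s_0\,\alpha N.\]
Dividing by $\alpha N$ proves the theorem. \qed

\end{document}
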